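\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rn}[1]{[\![#1]\!]}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Stationary coupled KPZ systems]{Stationary solutions of coupled KPZ systems of Bellman type on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Coupled KPZ equation; Bellman system; stationary solution; singular drift; maximum principle}
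\subjclass[2020]{60H15, 60H17, 35K40, 35B45, 35B50}

\begin{abstract}
We study the $N$-component KPZ system on the real line, driven by space-time white noise with an arbitrary nondegenerate covariance. Its steady states have been constructed under algebraic relations between the coefficients, which either make white noise invariant or linearize the system. We replace these relations by one-sided structural assumptions taken from the theory of Bellman systems. They define a nonempty open set of coupling tensors for every $N$. Under these assumptions, and without any smallness, we prove that for every mean slope there is a solution with space-time stationary increments. This gives the existence of nonequilibrium steady states for the Erta\c{s}--Kardar model in an open range of couplings. The main tool is a local maximum principle for systems with quadratic growth which survives renormalization.
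\end{abstract}

\maketitle

\section{Introduction}

The coupled KPZ system
\begin{equation}\label{kpz}
\partial_t h-\tfrac12 h_{xx}=\tfrac12\Gamma(h_x,h_x)+\sigma\xi
\end{equation}
describes the fluctuations of one-dimensional media with several conserved quantities, see \cite{EK,Sp}. Here $h$ takes values in $\R^N$, the map $\Gamma:\R^N\times\R^N\to\R^N$ is bilinear and symmetric, $\sigma$ is an invertible matrix and $\xi$ is an $\R^N$-valued space-time white noise. The physical theory starts from a steady state of the slope $h_x$ on the whole line. Such a state is explicit, namely white noise, if the tensor $\sigma^{-1}\Gamma(\sigma\cdot,\sigma\cdot)$ is fully symmetric. This is called the trilinear, or cyclic, condition. When it fails, the existence of a steady state is an open problem. Roy, Dhar, Kulkarni and Spohn \cite{RDKS} take it as a hypothesis in their study of the Erta\c{s}--Kardar model.

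Funaki and Hoshino \cite{FH} solved \eqref{kpz} on the circle for short times, building on \cite{Ha,GIP,GP}. Under the trilinear condition they proved that white noise is invariant, and together with \cite{HM} this gives global solutions on the circle. They also treated the systems which decouple under the Cole--Hopf transform. For one scalar equation much more is known. We refer to \cite{PR,ZZZ} for pathwise solutions on the line, to \cite{SS} for global solutions of the generalised KPZ equation, and to \cite{BL,DGR} for stationary solutions on the line with spatially regular noise. These constructions rely on scalar tools, such as the Cole--Hopf transform or comparison principles, which are missing for systems.

In the present paper we construct stationary solutions of \eqref{kpz} on the line, with any prescribed mean slope, for an open set of tensors $\Gamma$ and all $\sigma$. No invariant measure is known beforehand, and no linearization is available. We are not aware of an earlier construction of this kind for a system.

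The starting point is the maximum principle of Bensoussan, Bul\'{\i}\v{c}ek and Frehse \cite{BBF17,BBF12} for Bellman systems. They do not estimate the components $u^i$. They bound $-\sum_j u^j$ and $u^i-\eps_0\sum_ju^j$ from above, using that exponentials of these combinations are subsolutions, and they use the coerciveness of the sum to control the gradient. The formulation by positively spanning vectors appears in \cite{XZ}. The method does not apply to \eqref{kpz} as it stands, because a renormalized square has no sign. We therefore subtract a local solution. This restores the sign, but creates a matrix drift of regularity below $-1/2$ which mixes the components. Our key estimate, Lemma~\ref{Lkey}, shows that this drift is absorbed by the dissipation of the exponentials, however large the solution is.

Several other ideas are borrowed. The expansion in Lemma~\ref{Lkey} is an $L^1$ variant of the paracontrolled ansatz \cite{GIP}. The decay of oscillation in Lemma~\ref{Losc} follows the weak Harnack approach of Caffarelli \cite{Ca}. The level decomposition in Lemma~\ref{Lsup} comes from greedy lattice animals \cite{CGGK}. Bounding the variance of the slope by the growth rate of the height is the strategy used in \cite{DGR} for the scalar equation.

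\section{Formulation of the problem}

\subsection{The regularized system and the notion of solution}\label{SSsol}
We write $\cL:=\partial_t-\frac12\partial_x^2$, and $P_t$ and $G_t$ for its semigroup and kernel. Fix an even smooth function on $\R$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $j\ge0$, let $S_j$ be the Fourier multiplier in $x$ whose symbol is this function dilated by $2^j$. We put $\Delta_0:=S_0$ and $\Delta_j:=S_j-S_{j-1}$.

Let $\varphi\in C_c^\infty(\R)$ be even with integral one. Let $\xi_\eps$ be the convolution of $\xi$ in $x$ with $\eps^{-1}\varphi(\cdot/\eps)$. We take $\eps\le\bar\eps$, with $\bar\eps$ so small that this kernel is supported in $(-\frac14,\frac14)$. The regularized system is
\begin{equation}\label{reg}
\cL h=\tfrac12\Gamma(h_x,h_x)-C_\eps+\sigma\xi_\eps ,
\end{equation}
where $C_\eps\in\R^N$ are the renormalization constants of \cite{FH} for $\T=\R/\Z$.

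We use the following results of \cite[Theorem~2.1 and Section~3]{FH}, with the exponents $\kappa=0.45$ and $\lambda=\mu=0.4$ there. From a white noise on $\R\times\T$ one builds a \emph{driver} $\mathbb H_\eps$, a finite family of processes in the Wiener chaoses of order at most four. Its first members $H_1,H_2,H_3$ satisfy
\[
\cL H_1=\sigma\xi_\eps,\qquad \cL H_2=\tfrac12\Gamma(V,V)-c_\eps,\qquad V:=\partial_xH_1 .
\]
Here $V$ is stationary, and the constant $c_\eps$ differs from $\frac12\E\Gamma(V,V)$ by a bounded quantity. The norm of the driver on the time interval $[0,2]$ dominates the norms of $H_1$, $H_2$, $H_3$ in $C_tC^{\kappa}$, $C_tC^{2\kappa}$ and $C_tC^{1+\kappa}\cap C^{1/4}_tL^\infty$, respectively.
\begin{itemize}
\item[(F1)] As $\eps\to0$, $\mathbb H_\eps$ converges in this norm to a driver $\mathbb H$, in every $L^q(\mathbb P)$, $q<\infty$.
\item[(F2)] For every driver and every $s\in[0,1]$, the paracontrolled solution $\bar h$ with $\bar h(s)=(H_1+H_2+H_3)(s)$ exists on $[s,s+T_*]$, where $T_*\le1$. Both $1/T_*$ and the norm of $\bar h-H_1-H_2-H_3$ in $C_tC^1\cap C_t^{1/4}L^\infty$ are bounded by a polynomial in the norm of the driver. The solution depends continuously on the driver in $C_tC^\kappa$, and for $\mathbb H_\eps$ it solves \eqref{reg}.
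\end{itemize}

Now let $\xi$ be a white noise on $\R^2$. We denote by $\xi^{x_0}$ the $1$-periodic extension of its restriction to $\{|x-x_0|<\frac12\}$. A \emph{reference solution at $x_0$} is a function $\bar h$ given by (F2) for the limiting driver of $\xi^{x_0}$, where $x_0$ and the origin of time are rational. The difference of two solutions needs no renormalization, and this leads to the following local notion.

\begin{Definition}\label{Dsol}
A continuous random field $h$ \emph{solves} \eqref{kpz} in an open subset of $\R^2$ if almost surely every point of this set has a neighbourhood $O\subset\{|x-x_0|<\frac14\}$, for some $x_0$, with the following property. There is a reference solution $\bar h$ at $x_0$, defined on $O$, such that $w:=h-\bar h$ satisfies $w_x\in L^2(O)$ and
\begin{equation}\label{weak}
\cL w=\tfrac12\Gamma(w_x,w_x)+\lim_{j\to\infty}\Gamma(S_j\bar h_x,w_x)\qquad\textrm{in }\mathcal D'(O).
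\end{equation}
The solution is \emph{non-anticipating} if, for each $t$, the noise after time $t$ is independent of the noise and of the increments of $h$ up to time $t$.
\end{Definition}

\subsection{Structural assumptions on $\Gamma$}
First, we assume coerciveness in one direction: there is $a_0\in\R^N$ such that
\begin{equation}\label{A1}
a_0\cdot\Gamma(p,p)<0\qquad\textrm{for all }p\ne0 .
\end{equation}
Second, we assume one-sided bounds in sufficiently many directions. Namely, there is a finite set $\cA\subset\R^N$, whose nonnegative linear combinations fill $\R^N$, such that
\begin{equation}\label{A2}
a\cdot\Gamma(p,p)<0\qquad\textrm{for all }a\in\cA\textrm{ and all }p\neq0\textrm{ with }a\cdot p=0 .
\end{equation}
Both conditions are open in $\Gamma$ and invariant under linear changes of the unknown. They do not involve $\sigma$ or the size of $\Gamma$.

In what follows, $c$ and $C$ are positive constants which may change from line to line. Unless stated otherwise, they depend only on $N$, $\Gamma$, $a_0$, $\cA$, $\sigma$ and the cut-off functions fixed above.

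\subsection{Prototypical examples}\label{SSex}
The first example has the structure of the Lagrangians in \cite{BBF17}. Let $g$ be a linear form, let $f^i$ be quadratic forms, and let
\begin{equation}\label{ex1}
\Gamma^i(p,p)=p^ig(p)+f^i(p),\qquad f^i(p)\le C(p^i)^2 ,
\end{equation}
where $\sum_if^i$ and $\sum_i\Gamma^i$ are positive definite. This includes $\Gamma^i(p,p)=(p^i)^2+\gamma p^i\sum_jp^j$ for all $\gamma>-1/N$.

The second example is the Erta\c{s}--Kardar model \cite{EK} with equal diffusivities, in the parametrization of \cite{RDKS}:
\begin{equation}\label{ex2}
\tfrac12\Gamma(p,p)=\bigl(2Xp^1p^2,\;Y(p^1)^2+(p^2)^2\bigr),\qquad X>\tfrac12,\quad Y>0 .
\end{equation}
For $\sigma=I$ it is trilinear only if $X=Y$, and the Cole--Hopf transform applies only if $X=1$.

\subsection{Statement of main results}
The first theorem gives estimates which are uniform in the regularization, in the volume and in time. We write $\osc$ for the diameter of the range of a function.

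\begin{Theorem}\label{T1}
Assume \eqref{A1} and \eqref{A2}. Let $L\in\N$, $\rho\in\R^N$ and $\eps\le\bar\eps$. Let $\xi$ be an $L$-periodic white noise, and let $h(0,x)-\rho x$ be smooth and $L$-periodic. Then the solution of \eqref{reg} is global. If $h(0,x)=\rho x$, then for all $M\in\N$ and $x\in\R$
\begin{equation}\label{main}
\E\sup_{t\le M}|h(t,x)-\rho x|+\E\int_0^M\Bigl(\osc_{[x,x+1]}h(t)\Bigr)^2dt\le CM(1+|\rho|^2),
\end{equation}
where $C$ is independent of $\eps$, $L$, $\rho$ and $M$.
\end{Theorem}

The second theorem is the existence result.

\begin{Theorem}\label{T2}
Assume \eqref{A1} and \eqref{A2}.
\begin{itemize}
\item[i)] For every $\rho\in\R^N$ there are, on some probability space, a white noise $\xi$ and a non-anticipating solution $h$ of \eqref{kpz} in $\R^2$ such that the law of
\[
\bigl(h(z+\cdot)-h(z),\;\xi(z+\cdot)\bigr)
\]
does not depend on $z\in\R^2$. Moreover,
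\begin{equation}\label{mom}
\E[h(t,x)-h(t,y)]=\rho(x-y),\qquad \E\Bigl(\osc_{[x,x+1]}h(t)\Bigr)^2\le C(1+|\rho|^2).
\end{equation}
\item[ii)] For every continuous $h_0:\R\to\R^N$ of at most linear growth there are, on some probability space, a white noise $\xi$ and a non-anticipating solution $h$ of \eqref{kpz} in $(0,\infty)\times\R$ which is continuous up to $t=0$ and satisfies $h(0)=h_0$.
\end{itemize}
In both cases $h$ is a limit in law, for locally uniform convergence, of solutions of \eqref{reg} with $\eps\to0$ and $L\to\infty$.
\end{Theorem}

In particular, for \eqref{ex2} the mean zero steady state postulated in \cite{RDKS} exists, and so does a steady state for every other mean slope. We do not prove uniqueness of solutions on the line, ergodicity of the steady states, or decay of their correlations. The range $X\le\frac12$ and unequal diffusivities are not covered.

\section{Algebraic estimates for the nonlinearity}

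In this section we put the assumptions into quantitative form and check them for the examples.

\begin{Lemma}\label{Lalg}
Assume \eqref{A1} and \eqref{A2}. After multiplying the elements of $\cA$ by positive numbers, there are $c_0>0$ and $\mu_a>0$ such that for all $p\in\R^N$ we have:
\begin{itemize}
\item[i)] coerciveness
\begin{equation}\label{coer}
a_0\cdot\Gamma(p,p)\le-2c_0|p|^2;
\end{equation}
\item[ii)] upper bounds
\begin{equation}\label{upper}
a\cdot\Gamma(p,p)\le(a\cdot p)^2-2c_0|p|^2\qquad\textrm{for }a\in\cA;
\end{equation}
\item[iii)] spanning
\begin{equation}\label{span}
\sum_{a\in\cA}\mu_aa=0,\qquad |p|\le C\max_{a\in\cA}a\cdot p .
\end{equation}
\end{itemize}
The tensors \eqref{ex1} and \eqref{ex2} satisfy \eqref{A1} and \eqref{A2}.
\end{Lemma}

\begin{proof}
Part i) follows by homogeneity. For ii), we claim that $a\cdot\Gamma(p,p)<n(a\cdot p)^2$ on the unit sphere for some $n\in\N$. Otherwise a limit point of counterexamples would violate \eqref{A2}. It remains to replace $a$ by $na$. The identity in iii) follows by writing $-\sum_{a\in\cA}a$ as a nonnegative combination of $\cA$. Writing $p\ne0$ as such a combination shows that $\max_aa\cdot p>0$, which gives the inequality.

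For \eqref{ex1}, let $\mathbf 1=(1,\dots,1)$ and $a_0=-\mathbf 1$. Let $\cA$ consist of $-\mathbf 1$ and the vectors $e_i-\eps_0\mathbf 1$, where $0<\eps_0<1/N$. The cone generated by $\cA$ contains $\pm\mathbf 1$ and every $e_i$, so it is $\R^N$. If $a=e_i-\eps_0\mathbf 1$ and $a\cdot p=0$, then the terms with $g$ cancel and $p^i=\eps_0\sum_jp^j$. Hence
\[
a\cdot\Gamma(p,p)=f^i(p)-\eps_0\sum_jf^j(p)\le(C\eps_0^2-c\eps_0)|p|^2 ,
\]
which is negative for small $\eps_0$.

For \eqref{ex2}, take $a_0=(0,-1)$ and $\cA=\{a_0,(1,\eps_0),(-1,\eps_0)\}$. For $a=(\pm1,\eps_0)$ and $p=(\mp\eps_0,1)$ we get $\frac12a\cdot\Gamma(p,p)=\eps_0(1-2X+Y\eps_0^2)$, which is negative for small $\eps_0>0$.
\end{proof}

\section{Uniform a priori estimates -- Proof of Theorem~\ref{T1}}

Throughout this section, $h$ is a solution as in Theorem~\ref{T1}. It is smooth in $x$. Until global existence has been proved, all statements refer to times before its possible blow-up. We fix
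\[
\beta:=\tfrac{13}{25},\qquad\alpha:=1-\beta=\tfrac{12}{25},\qquad\textrm{so that }2\beta-1=\beta-\alpha=\tfrac1{25}.
\]

\subsection{Estimates for the noise}
For $j\ge4$ and $\tau\ge0$, put
\[
\tilde\Delta_j:=S_{j+2}-S_{j-3},\qquad\cK_{j,\tau}:=\tilde\Delta_j\partial_xP_\tau,\qquad\omega_j(\tau):=4^je^{-4^j\tau/400}.
\]
The symbol of $\cK_{j,\tau}$ is supported at frequencies between $2^{j-3}$ and $2^{j+3}$. By scaling, its kernel $k_{j,\tau}$ satisfies
\begin{equation}\label{kern}
\int_\R(1+2^j|x|)|k_{j,\tau}(x)|\,dx\le C2^{-j}\omega_j(\tau),\qquad\int_0^\infty\omega_j\,d\tau=400 .
\end{equation}
Since the spectrum of a product lies in the sum of the spectra, we also have
\begin{equation}\label{spec}
\begin{aligned}
S_l(F\,\Delta_jb)&=S_l(\tilde\Delta_jF\,\Delta_jb)\qquad\textrm{if }l\le j-3,\\
S_l(S_lg\;F)&=S_l(S_lg\;S_{l+2}F).
\end{aligned}
\end{equation}

Let $B$ be a matrix field on $I\times\R$, where $I$ is a compact interval. We assume that $B$ is periodic in $x$ and continuous together with all its $x$-derivatives. We define $\rn B$ as the least $\delta$ such that, for all entries $b,b'$ of $B$ and all $s\le t$ in $I$,
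\begin{align}
\|S_jb(t)\|_{L^\infty}&\le\delta\,2^{\beta j}&&(j\ge0),\label{B1}\\
\bigl\|S_l\bigl(\Delta_jb(t)\,\cK_{j,t-s}b'(s)\bigr)\bigr\|_{L^\infty}&\le\delta^2\,2^{j/25-(j-l)/4}\omega_j(t-s)&&(j\ge4,\ 0\le l\le j).\label{B2}
\end{align}
We call $r=2^{-n}$, $n\ge0$, a dyadic scale. Rescaling by such an $r$ shifts all indices by $n$, and therefore
\begin{equation}\label{scal}
\rn{\,rB(s+r^2\,\cdot,\,r\,\cdot)\,}\le r^\alpha\rn B .
\end{equation}

For $z=(t_0,x_0)$ we set $\cO_z:=[t_0,t_0+1]\times[x_0-\frac14,x_0+\frac14]$. Let $\xi'$ be any white noise on $\R\times\T$ which agrees with $\xi$ on $[t_0,t_0+1]\times(x_0-\frac12,x_0+\frac12)$. Then $\xi'_\eps=\xi_\eps$ in $\cO_z$.

\begin{Lemma}\label{Lnoise}
There is a random variable $K=K_z\ge1$, which is a function of $\xi'$ and has all moments bounded uniformly in $\eps$ and $z$, with the following property. For every $s\in[t_0,t_0+1]$, the solution $\bar h$ of \eqref{reg} given by {\rm(F2)} for the noise $\xi'$ exists on $[s,s+1/K]$. On this interval $B:=\Gamma(\bar h_x,\cdot)$ satisfies $\rn B\le K$, and
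\begin{equation}\label{hol}
|\bar h(t,x)-\bar h(t',x')|\le K\bigl(|t-t'|^{1/2}+|x-x'|\bigr)^{1/3}.
\end{equation}
\end{Lemma}

\begin{proof}
We may take $t_0=0$. The Fourier coefficients of $V$ with $n\neq0$ are centred Gaussian, and
\[
\E\,\hat V^i(t,n)\hat V^{i'}(s,n')=\mathbf 1_{\{n'=-n\}}(\sigma\sigma^T)_{ii'}\hat\varphi(\eps n)^2e^{-2\pi^2n^2|t-s|}.
\]
Consider $\Xi:=S_l(\Delta_jV^i(t)\,\cK_{j,t-s}V^{i'}(s))(x)$ for $0\le s\le t\le2$. Its mean vanishes, since the covariance is even in $n$ and the symbol of $\cK_{j,t-s}$ is odd. It is a sum of at most $C2^{j+l}$ products $\hat V^i(t,n)\hat V^{i'}(s,n')$ with coefficients bounded by $C2^je^{-4^j(t-s)/128}$. By Wick's formula, $\tilde\Xi:=2^{(j-l)/2}\Xi/\omega_j(t-s)$ is bounded in $L^2(\mathbb P)$. By the same formula, it is $\frac12$-H\"older continuous in $(s,t,x)$ with values in $L^2(\mathbb P)$, with constant $C4^j$. Hence it is $\frac1{200}$-H\"older continuous with constant $C2^{j/50}$. Gaussian hypercontractivity and Kolmogorov's criterion give
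\[
\bigl\|\sup|\tilde\Xi|\bigr\|_{L^q(\mathbb P)}\le C_q2^{j/50}.
\]
In the same way $\|\sup|S_jV|\|_{L^q(\mathbb P)}\le C_q2^{j/2+j/100}$. Summing over $j$ and $l$, we see that $V$ satisfies \eqref{B1} and \eqref{B2} with a constant that has bounded moments.

By (F1) and (F2), $\bar h-H_1$ is bounded in $C_tC^{3/4}$ by such a constant. So $\|S_j(\bar h_x-V)\|_{L^\infty}$ is of order $2^{j/4}$. By \eqref{kern}, the terms in \eqref{B2} which contain $\bar h_x-V$ are of order $2^{(\beta-3/4)j}\omega_j$. This is enough, because $\beta-\frac34\le\frac1{25}-\frac14$.

The bound \eqref{hol} is contained in (F1) and (F2), except for the time regularity of $H_1$ and $H_2$. For the Gaussian field $H_1$ it is classical. For $H_2$ we write
\[
H_2(t)-H_2(s)=(P_{t-s}-1)H_2(s)+\int_s^tP_{t-t'}\cL H_2(t')\,dt' .
\]
The first term is bounded by $C|t-s|^\kappa\|H_2(s)\|_{C^{2\kappa}}$. The mean of $\cL H_2$ is bounded. Its Fourier coefficients are uncorrelated, with time covariance at most $C|t'-t''|^{-1/2}$. Thus the second term has second moment at most $C|t-s|$. Hypercontractivity and Kolmogorov's criterion finish the proof.
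\end{proof}

In the part of $\cO_z$ where $s\le t\le s+1/K$, the difference $w:=h-\bar h$ is a classical solution of
\begin{equation}\label{weq}
\cL w=\tfrac12\Gamma(w_x,w_x)+Bw_x .
\end{equation}

\subsection{Estimates for the singular drift}
This subsection is deterministic. Let $r$ be a dyadic scale, let $I$ be a compact interval of length at most $r^2$ with left endpoint $s$, and let $J=(x_-,x_+)$ be a bounded interval. We define $d:J\to(0,r)$ by
\[
\frac1{d(x)}:=\frac1r+\frac1{x-x_-}+\frac1{x_+-x}.
\]
A \emph{weight} is a bounded, positive, Lipschitz function $m$ on $J$ with $d\,|m'|\le4m$. It is essential that part i) below requires no bound on $w$.

\begin{Lemma}\label{Lkey}
There is $\delta_0>0$ with the following property. Let $w\in C^{1,2}(I\times\bar J)$ solve \eqref{weq}, let $\delta:=r^\alpha\rn B\le\delta_0$, and let $m$ be a weight.
\begin{itemize}
\item[i)] If $\ell\in\cA\cup\{0\}$ and $\eta\in C^1(I\times J)$ satisfies $|\eta|+d\,|\eta_x|\le m$, then
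\begin{equation}\label{key}
\Bigl|\int_I\!\int_J\eta\,e^{\ell\cdot w}Bw_x\Bigr|\le C\delta\Bigl(\int_I\!\int_Jm\,e^{\ell\cdot w}\bigl(|w_x|^2+d^{-2}\bigr)+\int_Jm\,e^{\ell\cdot w(s)}\Bigr).
\end{equation}
\item[ii)] Let $J'\subset J$ be compact, and assume that $\sup|w|$ and $\int_I\int_Jm(|w_x|^2+d^{-2})$ are at most $M_0$. If $g$ is supported in $I\times J'$ and $|g|\le1$, then for $2^jr\ge2^{18}$
\begin{equation}\label{tail}
\Bigl|\int_I\!\int_Jg\,(B-S_jB)w_x\Bigr|\le C(M_0,m,J,J',r)\,2^{-j/25}\bigl(1+\|g_x\|_{L^2}^2\bigr).
\end{equation}
\end{itemize}
\end{Lemma}

\begin{proof}
By \eqref{scal} we may assume that $r=1$, $s=0$ and $\rn B\le\delta\le1$. We write $\|\cdot\|_q$ for the norm of $L^q(I\times\R)$, and $b$ for an arbitrary entry of $B$.

\emph{Step 1: Localization in the range of the solution.} Let $\theta$ be a primitive of $1/d$. It maps $J$ onto $\R$, and $|\theta''|\le|\theta'|^2$. We put $W:=(\theta(x),w)\in\R^{N+1}$, so that
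\[
|W_x|^2=d^{-2}+|w_x|^2\ge1 .
\]
A compactly supported function of $W$ vanishes near the endpoints of $J$, and we extend it by zero to $x\in\R$.

For $y\in\Z^{N+1}$, let $\mathcal C_y:=y+[-1,1]^{N+1}$, and let $\pi_y=\pi_0(\cdot-y)$ be a smooth partition of unity subordinate to these cubes. Let $\mathcal Q_y$ be the set of all functions $q=\psi(t,W)w^i_x$, where $\psi(t,\zeta)$ is measurable in $t$, $1$-Lipschitz in $\zeta$, and zero for $\zeta\notin\mathcal C_y$. Note that $|\psi|\le1$. We define
\begin{align*}
e_y&:=\int_I\!\int_J\mathbf 1_{\mathcal C_y}(W)|W_x|^2+\int_J\mathbf 1_{\mathcal C_y}(W(0)),\\
A_y&:=\sup_{q\in\mathcal Q_y,\;b,\;k\ge0}2^{-k/4}\sum_{j\ge k+4}\|\Delta_k(q\,\Delta_jb)\|_1,\qquad
D_y:=\sum_{|y'-y|_\infty\le6}(e_{y'}+A_{y'}).
\end{align*}
These numbers are finite, because $w_x$ is bounded and $b$ is smooth in $x$. For $q\in\mathcal Q_y$ we have $\|q\|_1\le e_y$. Splitting $b$ into $S_{k+3}b$ and the rest, we get
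\begin{equation}\label{prod}
\|\Delta_k(qb)\|_1\le C\delta2^{\beta k}e_y+2^{k/4}A_y .
\end{equation}
Our goal is to prove that
\begin{equation}\label{goal}
A_y\le C\delta D_y .
\end{equation}

Fix $y$ and $q=\psi(t,W)w^i_x\in\mathcal Q_y$. Then $q=gU_x$, where $g:=\psi(t,W)$ and $U:=u(W)$. Here $u$ is a smooth function with bounded derivatives, supported in $y+(-2,2)^{N+1}$ and equal to $\zeta^i-y^i$ near $\mathcal C_y$. The chain rule, \eqref{weq} and the partition of unity give
\begin{equation}\label{Ueq}
\cL U=f+\sum_\nu q_\nu b_\nu .
\end{equation}
The sum has at most $C$ terms, each $b_\nu$ is an entry of $B$, and $q_\nu/C\in\mathcal Q_{y_\nu}$ with $|y_\nu-y|_\infty\le3$. The function $f$ collects all terms which are bounded by $C|W_x|^2$. Therefore
\begin{equation}\label{basic}
\|f\|_1+\|U(0)\|_{L^1(\R)}+\|U_x\|_1+\|U_x\|_2^2+\|g_x\|_2^2\le CD_y .
\end{equation}

\emph{Step 2: Regularity of $q$.} For $j\ge4$, Duhamel's formula reads
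\begin{equation}\label{duh}
\tilde\Delta_jU_x(t)=\cK_{j,t}U(0)+\int_0^t\cK_{j,t-s}\Bigl(f+\sum_\nu q_\nu b_\nu\Bigr)(s)\,ds .
\end{equation}
We have $\cK_{j,\tau}=\cK_{j,\tau}\sum_{|k-j|\le3}\Delta_k$. Hence \eqref{kern}, \eqref{prod} and \eqref{basic} give $\|\Delta_jU_x\|_1\le C2^{-\alpha j}D_y$. For $j<4$ this bound follows from \eqref{basic}. Summing over $j$, we see that a shift by $\varsigma$ in $x$ changes $U_x$ by at most $C|\varsigma|^\alpha D_y$ in $L^1$. Moreover,
\[
\|(g(\cdot+\varsigma)-g)U_x\|_1\le|\varsigma|\,\|g_x\|_2\|U_x\|_2 .
\]
Together with $\|q\|_1\le e_y$, this yields for all $\varsigma\in\R$ and $l\ge0$
\begin{equation}\label{qreg}
\|q(\cdot+\varsigma)-q\|_1\le C|\varsigma|^\alpha D_y,\qquad\|q-S_lq\|_1\le C2^{-\alpha l}D_y .
\end{equation}
Only indices within distance $3$ of $y$ were used. So \eqref{qreg} also holds for every $q_\nu$, with the same $D_y$.

\emph{Step 3: Expansion of $U_x$.} We claim that for $j\ge4$
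\begin{equation}\label{expa}
\tilde\Delta_jU_x(t)=\sum_\nu\int_0^tq_\nu(s)\,\cK_{j,t-s}b_\nu(s)\,ds+E_j(t),\qquad\|E_j\|_1\le C2^{-3j/4}D_y .
\end{equation}
In \eqref{duh}, the terms with $U(0)$ and $f$ have norm at most $C2^{-j}D_y$. By the definition of $A_{y_\nu}$, the term with $q_\nu(b_\nu-S_{j+6}b_\nu)$ has norm at most $C2^{-j}2^{j/4}D_y$. Finally, since $\cK_{j,\tau}S_{j+6}=\cK_{j,\tau}$,
\[
\bigl[\cK_{j,\tau}(q_\nu S_{j+6}b_\nu)-q_\nu\cK_{j,\tau}b_\nu\bigr](x)=\int k_{j,\tau}(\varsigma)\bigl(q_\nu(x-\varsigma)-q_\nu(x)\bigr)S_{j+6}b_\nu(x-\varsigma)\,d\varsigma .
\]
By \eqref{kern}, \eqref{B1} and \eqref{qreg}, this contributes at most $C2^{-j}2^{(\beta-\alpha)j}D_y$. The claim follows.

\emph{Step 4: Interaction of high frequencies.} For $j\ge k+4$, the first identity in \eqref{spec} and \eqref{qreg} give
\begin{equation}\label{crude}
\|\Delta_k(q\,\Delta_jb)\|_1\le C\|\tilde\Delta_jq\|_1\,\delta2^{\beta j}\le C\delta\,2^{j/25}D_y .
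\end{equation}
For $j\ge2k+18$ we prove the better bound
\begin{equation}\label{fine}
\|\Delta_k(gU_x\,\Delta_jb)\|_1\le C\delta\,2^{-j/25}\bigl(D_y+\|g_x\|_2^2\bigr).
\end{equation}
Its proof uses nothing about $g$ except $|g|\le1$ and $g_x\in L^2$.

Let $l:=\lceil2j/3\rceil$, so that $k+1\le l\le j-5$. First,
\[
\|(g-S_lg)U_x\,\Delta_jb\|_1\le C\delta\,2^{\beta j-l}\|g_x\|_2\|U_x\|_2 ,
\]
which is admissible since $\beta-\frac23<-\frac1{25}$. Next, by both identities in \eqref{spec},
\[
\|\Delta_k(S_lg\;U_x\,\Delta_jb)\|_1\le C\|S_{l+2}(\tilde\Delta_jU_x\,\Delta_jb)\|_1 .
\]
We insert \eqref{expa}. The error $E_j$ contributes at most $C\delta2^{(\beta-3/4)j}D_y$, which is admissible. The other terms are
\[
\int_0^tS_{l+2}\bigl(q_\nu(s)\,\Xi(s,t)\bigr)\,ds,\qquad\Xi(s,t):=\Delta_jb(t)\,\cK_{j,t-s}b_\nu(s).
\]
By \eqref{kern} and \eqref{B1} we have $|\Xi|\le C\delta^22^{j/25}\omega_j(t-s)$. So by \eqref{qreg}, replacing $q_\nu$ with $S_{l+2}q_\nu$ costs at most $C\delta^22^{j/25-\alpha l}D_y$. After this replacement, \eqref{spec} allows us to replace $\Xi$ with $S_{l+4}\Xi$. Then \eqref{B2} gives the bound $C\delta^22^{j/25-(j-l)/4}D_y$. Both bounds are admissible, because $\frac1{25}-\frac{2\alpha}3$ and $\frac1{25}-\frac1{12}$ are less than $-\frac1{25}$. This proves \eqref{fine}.

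We sum \eqref{crude} over $k+4\le j<2k+18$ and \eqref{fine} over $j\ge2k+18$. By \eqref{basic} the result is at most $C\delta2^{2k/25}D_y$, and \eqref{goal} follows.

\emph{Step 5: Summation.} For $\zeta=(\zeta^0,\zeta')\in\R\times\R^N$, put $\mathfrak m(\zeta):=m(\theta^{-1}(\zeta^0))e^{\ell\cdot\zeta'}$. Then $\log\mathfrak m$ is Lipschitz with constant $C$. The sum $\sum_y\mathfrak m(y)A_y$ is finite. Indeed, $w$ and $m$ are bounded, and $A_y$ is at most a fixed multiple of the measure of $\{(t,x):W\in\mathcal C_y\}$. We multiply \eqref{goal} by $\mathfrak m(y)$ and sum over $y$. For small $\delta_0$ the terms with $A_{y'}$ can be absorbed, and we get
\begin{equation}\label{sum}
\sum_y\mathfrak m(y)A_y\le C\delta\sum_y\mathfrak m(y)e_y .
\end{equation}
The last sum is at most $C$ times the bracket in \eqref{key}.

Each function $\pi_y(W)\,\eta\,e^{\ell\cdot w}w^i_x$ is $C\mathfrak m(y)$ times an element of $\mathcal Q_y$. Since $\int F\,dx=\int\Delta_0F\,dx$, the estimate \eqref{key} follows from \eqref{prod} with $k=0$ and \eqref{sum}.

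In ii), only a bounded number of the functions $g\,\pi_y(W)$ are nonzero. For these $y$ the numbers $D_y$ are bounded, by \eqref{sum} with $\ell=0$. We apply \eqref{fine} with $k=0$ and with $g\,\pi_y(W)$ in place of $g$. Summing over the frequencies above $j$ gives \eqref{tail}.
\end{proof}

\subsection{Local estimates for $h$}
We now show that the exponentials $e^{a\cdot h}$ are almost subsolutions of the heat equation. For an interval $J=(x-R,x+R)$ we use the cut-off
\[
\chi(y):=\bigl(1-(y-x)^2/R^2\bigr)_+^4 .
\]
It is a weight on $J$, and it satisfies
\begin{equation}\label{chi}
|\chi'|^2/\chi+|\chi''|\le CR^{-2},\qquad\chi\,d^{-2}\le C(r^{-2}+R^{-2}).
\end{equation}

\begin{Lemma}\label{Lsub}
There is $c_1\in(0,\frac12]$ with the following property. Let $Q=[t-\tau,t]\times[x-R,x+R]\subset\cO_z$, where $0<\tau\le R^2$ and $K_zR^{1/3}\le c_1$. Then for all $a\in\cA$
\begin{equation}\label{sub}
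e^{a\cdot h(t,x)}\le\int_{x-R}^{x+R}G_\tau(x-y)\,e^{a\cdot h(t-\tau,y)}\,dy+C\Bigl(\frac\tau{R^2}+K_zR^{1/3}\Bigr)\sup_Qe^{a\cdot h}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $s:=t-\tau$, and let $\bar h$ be given by Lemma~\ref{Lnoise}. By \eqref{hol}, the oscillation of $\bar h$ on $Q$ is at most $CKR^{1/3}$. It is therefore enough to prove \eqref{sub} for $w=h-\bar h$.

Put $\phi:=e^{a\cdot w}$ and $\phi^*:=\sup_Q\phi$. By \eqref{weq} and \eqref{upper},
\[
\cL\phi=\phi\bigl(a\cdot\cL w-\tfrac12(a\cdot w_x)^2\bigr)\le-c_0\phi|w_x|^2+\phi\,a\cdot Bw_x .
\]
With \eqref{chi} and Young's inequality we get, on $[s,t]\times\R$,
\begin{equation}\label{loc}
\cL(\chi\phi)+\tfrac{c_0}2\chi\phi|w_x|^2\le CR^{-2}\phi^*+\chi\phi\,a\cdot Bw_x .
\end{equation}
Write $\cL^{-1}F(t'):=\int_s^{t'}P_{t'-t''}F(t'')\,dt''$. Let $H$ be the supremum of $\cL^{-1}(\chi\phi|w_x|^2)$ over $[s,t]\times\R$, which is finite. We claim that
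\begin{equation}\label{J}
\bigl|\cL^{-1}(\chi\phi\,a\cdot Bw_x)\bigr|\le CKR^\alpha(H+\phi^*)\qquad\textrm{on }[s,t]\times\R .
\end{equation}

Fix a point $(t',x')$. We cover $[s,t')$ by the intervals $I_r:=[t'-r^2,t'-r^2/4]\cap[s,t']$ with dyadic $r\le2R$. On $I_r\times J$ we apply \eqref{key} with
\[
\ell=a,\qquad\eta(t'',y)=G_{t'-t''}(x'-y)\chi(y),\qquad m(y)=Cr^{-1}e^{-|y-x'|/r}\chi(y).
\]
This is allowed if $c_1$ is small. For $t''\in I_r$ we have
\[
r^{-1}e^{-|y-x'|/r}\le C\sum_{n\in\Z}e^{-|n|}G_{t'-t''}(x'+nr-y),
\]
and hence $\int_{I_r}\int_Jm\phi|w_x|^2\le CH$. By \eqref{chi}, the other two terms in the bracket of \eqref{key} are at most $C\phi^*$. So $I_r$ contributes at most $CKr^\alpha(H+\phi^*)$. Summing over $r$ gives \eqref{J}.

From \eqref{loc} and \eqref{J} we obtain, at every $t'\in[s,t]$,
\[
\chi\phi+\tfrac{c_0}2\cL^{-1}(\chi\phi|w_x|^2)\le P_{t'-s}(\chi\phi(s))+C\tau R^{-2}\phi^*+CKR^\alpha(H+\phi^*).
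\]
For small $c_1$ this first gives $H\le C\phi^*$. Evaluating the same inequality at $(t,x)$ then gives \eqref{sub} for $w$.
\end{proof}

Because $\cA$ spans positively, the one-sided estimates \eqref{sub} imply continuity. For a fixed point $(t,x)$, let $Q_r:=[t-r^2,t]\times[x-r,x+r]$.

\begin{Lemma}\label{Losc}
For all positive $M_0$, $K_0$, $r_0$ and $\varsigma$ there is $r_1\in(0,r_0]$, independent of $\eps$, $L$ and $h$, with the following property. If $Q_{r_0}\subset\cO_z$, $K_z\le K_0$ and $\osc_{Q_{r_0}}h\le M_0$, then $\osc_{Q_{r_1}}h\le\varsigma$.
\end{Lemma}

\begin{proof}
Put $M_a(r):=\sup_{Q_r}a\cdot h$ and $\Omega(r):=\sum_a\mu_aM_a(r)$. By \eqref{span}, at every point of $Q_r$ we have
\begin{equation}\label{Om}
\Omega(r)=\sum_{a\in\cA}\mu_a\bigl(M_a(r)-a\cdot h\bigr),
\end{equation}
and all terms are nonnegative. Hence $\Omega(r)$ is comparable to $\osc_{Q_r}h$.

Let $r\le r_0$ satisfy $K_0r^{1/3}\le c_1$, let $\vartheta\le\frac18$, and put $s:=t-2\vartheta^2r^2$. We apply \eqref{sub} at a point $(t',x')\in Q_{\vartheta r}$, with $R=r/2$ and $\tau=t'-s$. The kernel is at least $c/(\vartheta r)$ for $|y-x|\le\vartheta r$. We divide by $e^{M_a(r)}$, subtract both sides from $1$, and use that $c(M_0)v\le1-e^{-v}\le v$ for $0\le v\le|a|M_0$. This gives
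\[
M_a(r)-M_a(\vartheta r)\ge\frac{c_*}{2\vartheta r}\int_{x-\vartheta r}^{x+\vartheta r}\bigl(M_a(r)-a\cdot h(s,y)\bigr)\,dy-C(\vartheta^2+K_0r^{1/3}),
\]
where $c_*=c_*(M_0)\in(0,1)$ does not depend on $\vartheta$. Multiplying by $\mu_a$, summing and using \eqref{Om}, we find
\[
\Omega(\vartheta r)\le(1-c_*)\Omega(r)+C(\vartheta^2+K_0r^{1/3}).
\]
By iteration, $\Omega(\vartheta^nr)\le C(1-c_*)^nM_0+C(\vartheta^2+K_0r^{1/3})/c_*$. It remains to choose $\vartheta$ and $r$ small and $n$ large.
\end{proof}

\subsection{Uniform $L^\infty$ bounds}
The variables $K_z$ are not bounded uniformly in the volume. We handle this with a barrier which adapts to the noise, and with the independence of the noise in time.

\begin{Lemma}\label{Lsup}
Let $t_0\ge0$ and $M\in\N$. There is a $\frac12$-Lipschitz random function $\Pi\ge0$ with $\E\Pi(x)\le CM$ such that almost surely the following holds. If $a\in\cA$, $\Lambda\ge1$ and $\psi$ is a $\frac\Lambda2$-Lipschitz function with $a\cdot h(t_0,\cdot)\le\psi$, then
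\begin{equation}\label{sup}
a\cdot h(t,x)\le\psi(x)+CM\Lambda^2+\Pi(x)\qquad\textrm{for }t\in[t_0,t_0+M],\ x\in\R .
\end{equation}
\end{Lemma}

\begin{proof}
Let $x_n:=n/4$, and let $K_{i,n}$ be the variable of Lemma~\ref{Lnoise} for $z=(t_0+i-1,x_n)$. We choose $\xi'$ by completing the given piece of $\xi$ with an independent noise, and we make these choices $4L$-periodic in $n$. Then the families $(K_{i,n})_{n\in\Z}$, $i=1,\dots,M$, are independent.

\emph{Step 1: One time layer.} Write $K_n:=K_{1,n}$ and $v:=a\cdot h$. In this step $\psi\ge v(t_0,\cdot)$ need only be $\Lambda$-Lipschitz. We fix $\vartheta_0\le1$ and $c_2\le c_1$ so small that the coefficient of the supremum in \eqref{sub} is at most $e^{-2}/4$ whenever $\tau\le\vartheta_0R^2$ and $K_zR^{1/3}\le c_2$. With $\gamma:=\vartheta_0/12$ and $Z_n:=1+(K_n/c_2)^3$, we define
\[
\lambda(x):=\Lambda+\max_n\bigl(Z_n-\gamma|x-x_n|\bigr),\qquad\Psi(t,x):=\psi(x)+\frac4{\vartheta_0}(t-t_0)\lambda(x)^2 .
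\]
Let $m^*$ be the supremum of $v-\Psi$ over $[t_0,t_1]\times\R$, where $t_1\le t_0+1$ precedes the blow-up. It is finite, since $v(t,x)-v(t_0,x)$ is periodic in $x$.

Given $(t,x)$ with $t>t_0$, take $R:=1/\lambda(x)$ and $\tau:=\min\{\vartheta_0R^2,t-t_0\}$. If $x_n$ is a grid point nearest to $x$, then $R\le(c_2/K_n)^3\le\frac18$. So \eqref{sub} applies. Since $\lambda$ is $\gamma$-Lipschitz, we have $|\Psi(t',y)-\Psi(t',x)|\le2$ for $|y-x|\le R$. Hence $\Psi\le\Psi(t,x)+2$ on $Q$. On the bottom of $Q$ we have
\[
v\le m^*+\Psi(t,x)-2\quad\textrm{if }\tau=\vartheta_0R^2,\qquad v\le\Psi(t,x)+1\quad\textrm{if }\tau=t-t_0 .
\]
Thus \eqref{sub} gives $e^{m^*}\le\max\{e^{m^*-2},e\}+\frac14e^{m^*}$, and so $m^*\le2$.

For the index $n$ which attains the maximum in $\lambda(x)$, we have $\lambda(x)\le\Lambda+Z_n$ and $\gamma|x-x_n|\le Z_n$. Therefore
\[
2+\frac4{\vartheta_0}\lambda(x)^2+2\Lambda|x-x_n|\le C(\Lambda^2+K_n^6).
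\]
We conclude that throughout the layer
\[
v(t,x)\le\psi^+(x):=\sup_n\bigl[\psi(x_n)+C(\Lambda^2+K_n^6)-\Lambda|x-x_n|\bigr].
\]
The function $\psi^+$ is finite and $\Lambda$-Lipschitz, and $\psi^+\ge\psi$.

\emph{Step 2: Iteration.} We apply Step 1 to the $M$ layers in turn. The initial function is $\frac\Lambda2$-Lipschitz, so half of the penalty pays for moving its argument to $x$. This gives \eqref{sup} with
\[
\Pi(x):=\sup_{n_1,\dots,n_M}\sum_{i=1}^M\bigl(F_{i,n_i}-\tfrac12|x_{n_{i+1}}-x_{n_i}|\bigr),\qquad F_{i,n}:=CK_{i,n}^6\ge1,
\]
where $x_{n_{M+1}}$ stands for $x$.

\emph{Step 3: The mean of $\Pi$.} We have $F\le\sum_{k\ge0}2^{k+1}\mathbf 1_{\{F\ge2^k\}}$ and $\frac12=\sum_{k\ge0}2^{-k-2}$. Hence $\Pi\le\sum_k\Pi_k$, where $\Pi_k$ is defined like $\Pi$, with rewards $2^{k+1}\mathbf 1_{\{F_{i,n}\ge2^k\}}$ and with $2^{-k-2}$ in place of $\frac12$. By the triangle inequality, we may delete from a path all layers in which it collects no reward. Consequently,
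\[
e^{2^{-k}\Pi_k(x)}\le\sum_{l=0}^M\;\sum_{i_1<\dots<i_l}\;\sum_{n_1,\dots,n_l}\;\prod_{j=1}^le^2\,\mathbf 1_{\{F_{i_j,n_j}\ge2^k\}}\exp\bigl(-4^{-k-1}|x_{n_{j+1}}-x_{n_j}|\bigr),
\]
where now $x_{n_{l+1}}$ stands for $x$. By Lemma~\ref{Lnoise}, $\mathbb P(F_{i,n}\ge2^k)\le C16^{-k}$. The layers are independent, and each sum over $n_j$ contributes a factor $C4^k$. So the right-hand side has mean at most $(1+C4^{-k})^M$. By Jensen's inequality $\E\Pi_k(x)\le CM2^{-k}$, and we sum over $k$.
\end{proof}

We can now prove global existence. Let $X_\eps$ solve $\cL X_\eps=\sigma\xi_\eps$ with $X_\eps(0)=0$, and put $v:=h-\rho x-X_\eps$. On bounded time intervals we have $|\cL v|\le C'(1+|v_x|^2)$, with a random $C'$ depending on $\eps$. By classical theory, the solution can be continued as long as $v_x$ stays bounded.

Assume that it blows up at a finite time $T^*$. By Lemma~\ref{Lsup} and \eqref{span}, $v$ is bounded on $[0,T^*)$. By Lemma~\ref{Losc}, used for rational $z$, it is uniformly continuous. Take points $(t,x)$ with $t\to T^*$ at which $|v_x|$ equals its maximum $N_*$ over $[0,t]\times\R$, with $N_*\to\infty$. The interior gradient estimate for the heat equation on $Q_r$, with $r=\vartheta/N_*$, gives
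\[
N_*\le\frac C\vartheta N_*\osc_{Q_r}v+CC'\vartheta\,\frac{1+N_*^2}{N_*}.
\]
This is impossible if we first take $\vartheta$ small and then $N_*$ large. Hence the solution is global.

If $h(0,x)=\rho x$, we use \eqref{sup} with $\psi(x)=(a\cdot\rho)x$ and $\Lambda=C(1+|\rho|)$. By \eqref{span},
\begin{equation}\label{growth}
\E\sup_{t\le M}|h(t,x)-\rho x|\le CM(1+|\rho|^2).
\end{equation}

\subsection{Uniform estimates for the slope}
It remains to bound the second term in \eqref{main}. Here we use the coerciveness. Let $z=(t_0,x_0)$ and $K=K_z$, and let $\chi$ be the cut-off for $J=(x_0-\frac14,x_0+\frac14)$. Let $r$ be a dyadic scale with $Kr^{1/3}\le c_3$, where $c_3$ is small, and let $I=[s,s+r^2]\subset[t_0,t_0+1]$. For $w=h-\bar h$, the relations \eqref{weq}, \eqref{coer} and \eqref{chi} give
\[
\frac d{dt}\int\chi\,a_0\cdot w+\frac{c_0}2\int\chi|w_x|^2\le C+\int\chi\,a_0\cdot Bw_x .
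\]
We integrate over $I$ and use \eqref{key} with $\ell=0$, $\eta=\chi$ and $m=5\chi$. For small $c_3$ this yields
\begin{equation}\label{en}
\int\chi\,a_0\cdot w(s+r^2)+\frac{c_0}4\int_I\!\int\chi|w_x|^2\le\int\chi\,a_0\cdot w(s)+C .
\end{equation}
Let $J_0:=[x_0-\frac18,x_0+\frac18]$. By \eqref{hol},
\[
\Bigl(\osc_{J_0}h(t)\Bigr)^2\le C\int\chi|w_x|^2+CK^2,\qquad|\bar h(s+r^2)-\bar h(s)|\le1 .
\]
We take the largest admissible $r$ and sum \eqref{en} over the $r^{-2}\le CK^6$ intervals which make up $[t_0,t_0+1]$. We get
\[
\int\chi\,a_0\cdot h(t_0+1)+c\int_{t_0}^{t_0+1}\Bigl(\osc_{J_0}h(t)\Bigr)^2dt\le\int\chi\,a_0\cdot h(t_0)+CK_z^6 .
\]
Now we sum over $t_0=0,\dots,M-1$ and take expectations. The terms with $a_0\cdot h$ telescope, and what remains of them is bounded by \eqref{growth}. Since $[x,x+1]$ is covered by four translates of $J_0$, we obtain \eqref{main}. The proof of Theorem~\ref{T1} is complete.

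\section{Existence of solution -- Proof of Theorem~\ref{T2}}

We first prove part i). Let $\xi$ be a white noise on $\R^2$, and let $\xi^{(n)}$ be the $n$-periodic extension of its restriction to $\{|x|<n/2\}$. Let $\eps_n\to0$, and let $\tau_n$ be uniformly distributed on $[0,n]$ and independent of $\xi$. We solve \eqref{reg} with $\eps=\eps_n$ and the noise $\xi^{(n)}$, starting from $\rho x$ at time $-\tau_n$. For earlier times we extend the solution by $\rho x$. We subtract its value at $(0,0)$ and call the result $h_n$.

The joint law of $\xi^{(n)}$ and the increments of $h_n$ is invariant under shifts in $x$. Under a shift by $s$ in time, it changes by at most $2|s|/n$ in total variation. By Theorem~\ref{T1}, for every $t\le0$,
\begin{equation}\label{momn}
\E[h_n(t,x)-h_n(t,y)]=\rho(x-y),\qquad\E\Bigl(\osc_{[x,x+1]}h_n(t)\Bigr)^2\le C(1+|\rho|^2).
\end{equation}

\subsection{Compactness}\label{SScomp}
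Fix $T\in\N$. The sequence $\osc_{[i,i+1]}h_n(-T)$, $i\in\Z$, is stationary, and its mean is bounded by \eqref{momn}. By the maximal ergodic inequality, the random variables
\[
\Theta_n:=\sup_{x\in\R}\frac{|h_n(-T,x)-h_n(-T,0)|}{1+|x|}
\]
are tight. The event $\{\tau_n\ge T\}$ has probability tending to one. On this event we apply Lemma~\ref{Lsup} on the time interval $[-T,T]$, with
\[
\psi(x)=a\cdot h_n(-T,0)+|a|\Theta_n(1+|x|).
\]
This is allowed because the lemma holds for all $\psi$ and $\Lambda$ simultaneously. By \eqref{span}, the oscillations of $h_n$ on $[-T,T]^2$ are tight. Lemma~\ref{Losc}, used for finitely many rectangles $\cO_z$, then gives equicontinuity on smaller squares with probability arbitrarily close to one. Since $h_n(0,0)=0$, the sequence $h_n$ is tight in $C_{\rm loc}(\R^2;\R^N)$.

\subsection{Limit $n\to\infty$}\label{SSlim}
Along a subsequence, $(h_n,\xi)$ converges in law to a pair which we denote by $(h,\xi)$. On every compact set $\xi^{(n)}=\xi$ for large $n$. So the invariance properties above give the stationarity in Theorem~\ref{T2}. The relations \eqref{mom} follow from \eqref{momn} at $t=0$, by uniform integrability and Fatou's lemma, and then for all $t$ by stationarity. The limit is non-anticipating, because independence is preserved under convergence in law.

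For each $z=(t_0,x_0)\in\mathbb Q^2$ we take $\xi'=\xi^{x_0}$ in Lemma~\ref{Lnoise}. We add to $(h_n,\xi)$ the corresponding driver $\mathbb H_{z,n}$ and the variable $K_{z,n}$ for $\eps=\eps_n$. The variables $K_{z,n}$ are tight. By (F1), the drivers converge in probability to the limiting driver $\mathbb H_z$ of $\xi^{x_0}$. We pass to a further subsequence and use Skorokhod's representation. Thus we may assume that almost surely $h_n\to h$ locally uniformly, and that for every rational $z$ we have $\mathbb H_{z,n}\to\mathbb H_z$ and $\sup_nK_{z,n}<\infty$. From now on we fix such a realization.

\subsection{Identification of the nonlinearity -- proof of \eqref{weak}}\label{SSid}
Given a point of $\R^2$, choose a rational $z$ such that the point lies in the interior of $\cO_z$. Choose a dyadic $r$ and an interval $I=[s,s+r^2]\subset[t_0,t_0+1]$ which contains the time of the point in its interior. We take $r$ so small that \eqref{en} and Lemma~\ref{Lkey} apply for all $n$, and that (F2) applies to $\mathbb H_z$ on $I$. Let $J:=(x_0-\frac14,x_0+\frac14)$.

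By (F2), the functions $\bar h_n$ of Lemma~\ref{Lnoise} converge in $C(I;C^\kappa)$ to a reference solution $\bar h$. Put $B_n:=\Gamma(\partial_x\bar h_n,\cdot)$ and $B:=\Gamma(\bar h_x,\cdot)$. Then $w_n:=h_n-\bar h_n$ converges to $w:=h-\bar h$ uniformly on $I\times J$. Also $S_jB_n\to S_jB$ uniformly for each $j$. By \eqref{en}, the integrals $\int_I\int\chi|\partial_xw_n|^2$ are bounded. Hence \eqref{tail} holds for $(w_n,B_n)$ with a constant independent of $n$.

We first show that the gradients converge strongly. Let $\eta$ be smooth and compactly supported in the interior of $I\times J$, with $0\le\eta\le1$. For $v:=w_n-w_{n'}$ we have
\[
\iint\eta|v_x|^2=\iint\bigl(\eta_t+\tfrac12\eta_{xx}\bigr)|v|^2+2\iint\eta\,v\cdot\cL v .
\]
We express $\cL v$ by \eqref{weq}. The quadratic terms contribute at most $C'\sup|v|$, where $C'$ does not depend on $n$ and $n'$. We split $B_n$ into $S_jB_n$ and $B_n-S_jB_n$, and likewise $B_{n'}$. The first parts contribute at most $C'_j\sup|v|$. For the second parts we use \eqref{tail} with $g=\eta v^i$. These functions are bounded by $1$ for large $n,n'$, and their $x$-derivatives are bounded in $L^2$. So these parts contribute at most $C'2^{-j/25}$. Letting $n,n'\to\infty$ and then $j\to\infty$, we conclude that $\partial_xw_n\to w_x$ in $L^2_{\rm loc}$. In particular,
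\[
\Gamma(\partial_xw_n,\partial_xw_n)\to\Gamma(w_x,w_x)\qquad\textrm{in }L^1_{\rm loc}.
\]

By \eqref{weq}, the products $B_n\partial_xw_n$ therefore converge in the sense of distributions to $F:=\cL w-\frac12\Gamma(w_x,w_x)$. Finally, we let $n\to\infty$ in \eqref{tail} with a test function $g$. This gives
\[
\bigl|\langle F-(S_jB)w_x,\,g\rangle\bigr|\le C'(g)\,2^{-j/25}.
\]
So the limit in \eqref{weak} exists and equals $F$. This proves part i).

\subsection{The initial value problem}
For part ii), choose smooth $n$-periodic functions $h_{0,n}$ which converge to $h_0$ locally uniformly and satisfy $|h_{0,n}(x)|\le\Theta(1+|x|)$ with a fixed $\Theta$. Let $h_n$ solve \eqref{reg} with $\eps=\eps_n$, the noise $\xi^{(n)}$ and $h_n(0)=h_{0,n}$.

As in Section~\ref{SScomp}, Lemma~\ref{Lsup} shows that the suprema of $|h_n|$ on compact sets are tight, and Lemma~\ref{Losc} gives equicontinuity for $t>0$. Near $t=0$ we use \eqref{sub} with $\tau=t\le R^2$, together with \eqref{span}. If $|h_n|\le M_0$ on $[0,t]\times[x-R,x+R]$, this gives
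\[
|h_n(t,x)-h_{0,n}(x)|\le C(M_0)\Bigl(\osc_{[x-R,x+R]}h_{0,n}+\frac t{R^2}+K_zR^{1/3}\Bigr)
\]
for small $R$. Hence $h_n$ is tight in $C_{\rm loc}([0,\infty)\times\R;\R^N)$, and every limit takes the initial value $h_0$. The passage to the limit in Sections~\ref{SSlim} and~\ref{SSid} shows that every limit is a non-anticipating solution. The proof of Theorem~\ref{T2} is complete.

\end{document}
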